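\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hm}{\hat{\mathfrak m}}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\XX}{\boldsymbol X}
\newcommand{\Alg}{\mathscr A}
\newcommand{\Test}{\mathscr T}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Tube}{\mathfrak T}
\newcommand{\Leb}{\mathscr L}
\newcommand{\sfP}{\mathsf P}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\lip}{\operatorname{lip}}

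\title{Lagrangian flows and continuity equations for vector fields\\ of bounded deformation in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in $\RCD(K,N)$ spaces with $N<\infty$, the Ambrosio--Trevisan well-posedness theory remains valid when the symmetric derivative and the divergence of the vector field are only measures. The main tools are an estimate for the derivative of the distance which sees only the regular set, and a blow-up along a bundle of trajectories.

The result is new also in $\R^n$, where it gives uniqueness of regular Lagrangian flows for all $BD$ vector fields, and existence when the divergence is bounded from below. With no bound on the dimension we prove uniqueness when the symmetric derivative is bounded from above by an $L^1$ function. An example shows that, in the abstract setting of Ambrosio and Trevisan, this function cannot be replaced by a measure.
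\end{abstract}

\tableofcontents

\section{Introduction}

A vector field which is not Lipschitz may still have a well defined flow, if one only admits flows that do not concentrate the reference measure. DiPerna and Lions \cite{DL} discovered this for Sobolev vector fields. Ambrosio \cite{Am} extended it to $BV$ vector fields with absolutely continuous divergence, and Bianchini and Bonicatto \cite{BB} to nearly incompressible $BV$ vector fields. Distances between trajectories are changed only by the symmetric part $E\bb$ of the derivative, so one expects that $E\bb$ alone should matter. This is known when $E\bb\in L^1$ \cite{CP} and, under further assumptions, when $E\bb$ is a measure without Cantor part \cite{ACM,ADM,ABRV}. For the full class $BD$, in which $E\bb$ is an arbitrary measure, the recent paper \cite{ABRV} records that even the existence of the regular Lagrangian flow of a divergence-free field is open.

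Ambrosio and Trevisan \cite{AT} built a version of the theory in metric measure spaces $(X,d,\mm)$. Their uniqueness theorem \cite[Thm.~5.4]{AT} requires $\Div\bb_t\in L^q+L^\infty$ and a \emph{deformation of type $(r,s)$}, that is,
\begin{equation}\label{eq:type}
\Big|\int D^{sym}\bb_t(f,g)\,d\mm\Big|\le c(t)\,\|\nabla f\|_r\|\nabla g\|_s,\qquad \frac1q+\frac1r+\frac1s=1,
\end{equation}
with $c\in L^1(0,T)$, $q>1$ and $r,s<\infty$. In a smooth space this means $E\bb\in L^q$. They point out in \cite[\S9.1]{AT} that the $W^{1,1}$ and $BV$ cases are not reached. Later work on flows in $\RCD$ spaces, such as \cite{BS,De}, relies on their theorem with $q=2$.

The aim of this paper is to reach the endpoint $q=1$, $r=s=\infty$ of \eqref{eq:type}, which in $\R^n$ is the $BD$ condition. Let $X$ be an $\RCD(K,N)$ space with $N<\infty$ and let $|\bb|\in L^1_t(L^1_x+L^\infty_x)$. Assume, only locally in space, that the deformation is of type $(\infty,\infty)$ and the divergence is a measure (Definition~\ref{def:BD}). We prove in Theorem~\ref{thm:main} that:
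\begin{itemize}
\item[(i)] there is at most one regular Lagrangian flow, and nonnegative bounded solutions to the continuity equation are unique;
\item[(ii)] the flow exists if the negative part of $\Div\bb$ belongs to $L^1_t(L^\infty_x)$;
\item[(iii)] if, in addition, $\Div\bb_t\ll\mm$, then bounded solutions of any sign are unique.
\end{itemize}
The additional assumption in (iii) cannot be dropped, as $\bb(x)=\operatorname{sign}x$ on $\R$ shows \cite[Example~1.1]{ABRV}. For $X=\R^n$ the theorem solves the $BD$ problem. On $\RCD(K,N)$ spaces it is, to our knowledge, new already for integrable deformations.

The paper has three parts.

\smallskip\noindent{\bf Part 1.} After the preliminaries of Section~\ref{sec:setup}, we show in Section~\ref{sec:BD} that a deformation of type $(\infty,\infty)$ is controlled by a measure $\mu$. We then estimate in terms of $\mu$ the rate $L(x,y)$ at which $\bb$ changes $d^2(x,y)$. This is a version for measures of the estimates obtained from the segment inequality in \cite{CC,De}. The proof combines the semigroup interpolation of \cite{AT} with the idea, used in \cite{GT}, of replacing geodesics by Brownian bridges. Since almost every geodesic lies in the regular set \cite{CN,De}, only the restriction of $\mu$ to this set enters the estimate.

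\smallskip\noindent{\bf Part 2.} In Section~\ref{sec:branch} we prove that trajectories do not branch. Since $\mu$ may be singular, we do not try to show that a commutator vanishes. If branching occurs, we find at each small scale $r$ a tube of width $r$ which contains a definite amount of branching trajectories. We parametrize time by the deformation felt by the tube, and use the trajectories in the tube as a moving frame. In the limit $r\to0$ we obtain a branching $BD$ vector field in $\R^n$. A second blow-up makes the polar of its symmetric derivative constant in space, and this forces $BV$ regularity. We then contradict the theorem of \cite{BB}, which we use as a black box. The argument is not quantitative; recall that Bressan's mixing estimate fails already in $BV$ \cite{BC}. Section~\ref{sec:flows} derives (i)--(iii).

\smallskip\noindent{\bf Part 3.} In Section~\ref{sec:abstract} we return to the abstract setting of \cite{AT}, which includes $\RCD(K,\infty)$ spaces. There we prove uniqueness for $q=1$ when the deformation is bounded from above by an integrable function. We also show that type $(\infty,\infty)$ is not sufficient in that generality. One case remains open: we do not know whether singular deformations can be allowed in every $\RCD(K,\infty)$ space.

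\section{Notation and setup}\label{sec:setup}

In Sections~\ref{sec:setup}--\ref{sec:flows}, $(X,d,\mm)$ is an $\RCD(K,N)$ space with $N<\infty$, of full support and not reduced to a point. Thus $X$ is proper and geodesic, and $\mm$ is doubling on bounded sets. We write $|\nabla f|=\sqrt{\Gamma(f)}$, and $\Delta$, $\sfP_t$ for the Laplacian and the heat semigroup. Constants $C$ may depend on the space and on a fixed bounded set containing the points under consideration.

\subsection{Regular set and heat kernel}

For $n\geq1$, consider the points $x$ at which $(X,d/r,\mm/\mm(B_r(x)),x)$ converges, as $r\downarrow0$, to $\R^n$ with normalized Lebesgue measure, in the pointed measured Gromov--Hausdorff sense. For exactly one $n$ these points form a set of full measure \cite{MN,BS}, which we denote by $\Reg$. For $\mm\otimes\mm$-a.e.\ $(x,y)$ the geodesic from $x$ to $y$ is unique \cite{GRS} and \emph{is contained in $\Reg$} \cite[\S6]{De}.

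Let $p^x_t=p_t(x,\cdot)$ be the heat kernel. The map $t\mapsto p_t^x$ is smooth with values in the bounded Lipschitz functions. For $x$ in a bounded set, $t$ small and $\delta\in(0,1)$, the following bounds hold on $X$:
\begin{gather}
C_\delta^{-1}e^{-d^2(x,\cdot)/((4-\delta)t)}\le \mm(B_{\sqrt t}(x))\,p^x_t\le C_\delta\, e^{-d^2(x,\cdot)/((4+\delta)t)},\label{eq:gauss}\\
|\nabla\log p_t^x|\le C\Big(\frac1{\sqrt t}+\frac{d(x,\cdot)}t\Big),\label{eq:ham}\\
\partial_t\log p^x_t=\frac{\Delta p_t^x}{p_t^x}\ge(1-Ct)|\nabla\log p_t^x|^2-\frac Ct.\label{eq:LY}
\end{gather}
The first is proved in \cite{JLZ}. The second follows from the first and Hamilton's estimate $t|\nabla\log\sfP_tu|^2\le(1+2K^-t)\log(\|u\|_\infty/\sfP_tu)$ \cite{JZ}, applied to $u=p^x_{t}$. The third is the Li--Yau inequality \cite[Thm.~1.2]{J}.

Let $\Alg$ be the algebra of compactly supported Lipschitz functions, and let $\Test$ consist of the $f\in\Alg\cap D(\Delta)$ with $\Delta f\in L^\infty$. The algebra $\Test$ is stable under composition with smooth functions vanishing at $0$ and contains cut-off functions \cite[Lemma~3.1]{MN}. In particular it is uniformly dense in $C_c(X)$. We write $f\in\Test_{loc}$ if $\chi f\in\Test$ for all $\chi\in\Test$, and we set $\lip f(z):=\lim_{\rho\downarrow0}\|\nabla f\|_{L^\infty(B_\rho(z))}$.

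\subsection{Derivations and regular plans}

As in \cite{AT}, a derivation is a linear map $f\mapsto df(\bb)$ on $\Alg$ which satisfies the Leibniz rule and $|df(\bb)|\le|\bb||\nabla f|$. By locality it acts on locally Lipschitz functions. We consider Borel families $\bb=(\bb_t)_{t\in(0,T)}$ with $|\bb|\in L^1_t(L^1_{loc})$. Weak convergence in $W^{1,2}_{loc}$ and truncation of $|\bb|$ give
\begin{equation}\label{eq:weak}
f_k\to f\text{ locally uniformly, }(f_k)\text{ locally equi-Lipschitz}\ \Longrightarrow\ df_k(\bb)\rightharpoonup df(\bb)\text{ in }L^1_{loc}.
\end{equation}
A \emph{bounded solution} to the continuity equation is a bounded function $u$ such that, for all $f\in\Alg$, the map $t\mapsto\int fu_t\,d\mm$ is absolutely continuous on $[0,T]$ with derivative $\int df(\bb_t)u_t\,d\mm$.

A \emph{regular plan} is a finite measure $\pi$ on $C([0,T];X)$ with two properties. First, its time marginals are bounded by $C\mm$. Second, it is concentrated on solutions to the ODE: for each $f\in\Alg$ and $\pi$-a.e.\ $\gamma$, the function $f\circ\gamma$ is absolutely continuous with derivative $df(\bb_t)(\gamma_t)$. Almost every curve is then absolutely continuous with speed at most $|\bb_t|(\gamma_t)$. A \emph{regular Lagrangian flow} is a Borel map $\XX$ with $\XX(0,x)=x$ and $\XX(t,\cdot)_\#\mm\le C\mm$, such that $\XX(\cdot,x)$ solves the ODE in the same sense for $\mm$-a.e.\ $x$ \cite[Def.~8.1]{AT}.

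Call $H(t,x)$ \emph{admissible} if, on bounded sets, it is Lipschitz in $x$ uniformly in $t$ and satisfies $|H(t,x)-H(s,x)|\le\int_s^tg$ for some $g\in L^1(0,T)$. Put $DH:=\partial_tH+dH_t(\bb_t)$. Mollifying in time and using \eqref{eq:weak}, one has, for every regular plan $\pi$,
\begin{equation}\label{eq:chain}
\frac d{dt}H(t,\gamma_t)=DH(t,\gamma_t)\qquad\text{for $\pi$-a.e.\ $\gamma$.}
\end{equation}
If $H$ has compact support and $\Div\bb_t$ is a measure, the definition of divergence gives
\begin{equation}\label{eq:ibp}
\frac d{dt}\int H\,d\mm=\int DH\,d\mm+\int H\,d(\Div\bb_t).
\end{equation}
Finally, we fix a symmetric Borel version of
\[
L_t(x,y):=d\big(d^2(\cdot,y)\big)(\bb_t)(x)+d\big(d^2(x,\cdot)\big)(\bb_t)(y).
\]
By Fubini's theorem, for $\pi$-a.e.\ $\gamma$ the function $H(t,x)=d^2(x,\gamma_t)$ is admissible and $DH=L_t(\cdot,\gamma_t)$. We tacitly discard the curves for which this fails.

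\section{Derivations with bounded deformation}\label{sec:BD}

For $f,g\in\Test$ set
\[
\mathcal B_t(f,g):=\int\big[df(\bb_t)\Delta g+dg(\bb_t)\Delta f\big]\,d\mm.
\]

\begin{definition}[Bounded deformation]\label{def:BD}
We say that $\bb$ has bounded deformation if for every bounded open set $U$ there is $c\in L^1(0,T)$ such that, for a.e.\ $t$,
\[
\Big|\int dh(\bb_t)\,d\mm\Big|\le c(t)\|h\|_\infty,\qquad|\mathcal B_t(f,g)|\le c(t)\|\nabla f\|_\infty\|\nabla g\|_\infty
\]
for all $h\in\Alg$ and $f,g\in\Test$ supported in $U$.
\end{definition}

\begin{remark}
The first inequality says that $\Div\bb_t$ is a Radon measure. When it is a function, the definition in \cite{AT} reads
\begin{equation}\label{eq:Dsym}
\int D^{sym}\bb_t(f,g)\,d\mm=-\frac12\mathcal B_t(f,g)+\frac12\int\Gamma(f,g)\Div\bb_t\,d\mm,
\end{equation}
so the second inequality is the local form of \eqref{eq:type} with $r=s=\infty$. By H\"older's inequality, every field covered by \cite[Thm.~5.4]{AT} has bounded deformation. In $\R^n$, integration by parts shows that every field in $L^1_t(BD_{loc})$ has bounded deformation.
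\end{remark}

\subsection{The deformation measure}

\begin{lemma}\label{lem:measure}
Let $\bb$ have bounded deformation and let $\chi\in\Test$. After replacing $\bb$ by $\chi\bb$, there is a finite, compactly supported measure $\mu=\mu_t\,dt$ such that $|\Div\bb_t|\le\mu_t$ and, for all $f,g\in\Test_{loc}$,
\begin{equation}\label{eq:measure}
|\mathcal B_t(f,g)|\le\int\lip f\,\lip g\,d\mu_t\qquad\text{for a.e.\ }t.
\end{equation}
\end{lemma}

\begin{proof}
Fix a bounded open set $U\supset\operatorname{supp}\chi$. For the original field and for $h\in\Test$ supported in $U$, define
\[
S_{f,g}(h):=\int\Big[df(\bb)\big(\Gamma(h,g)+h\Delta g\big)+dg(\bb)\big(\Gamma(h,f)+h\Delta f\big)-dh(\bb)\Gamma(f,g)\Big]d\mm,
\]
where $t$ is omitted. For $a\in\Test$ the chain rules give the identity
\[
\mathcal B(a\cos\lambda f,a\cos\lambda f)+\mathcal B(a\sin\lambda f,a\sin\lambda f)=\mathcal B(a,a)+\lambda^2S_{f,f}(a^2).
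\]
Let $U_1,\dots,U_k\subset U$ be disjoint open sets and let $|\nabla f_i|\le1$ on $U_i$. Let $a_i\in\Test$ be supported in $U_i$, with $|a_i|\le2$. We apply Definition~\ref{def:BD} to $\lambda^{-1}\sum a_i\cos\lambda f_i$ and to $\lambda^{-1}\sum a_i\sin\lambda f_i$. Letting $\lambda\to\infty$ we get $|\sum S_{f_i,f_i}(a_i^2)|\le8c(t)$. Any $h_i\in\Test$ supported in $U_i$ with $|h_i|\le1$ equals $(\chi_i\sqrt{2+h_i})^2-(\chi_i\sqrt2)^2$ for a suitable cut-off $\chi_i$. Hence
\begin{equation}\label{eq:disjoint}
\Big|\sum_iS_{f_i,f_i}(h_i)\Big|\le16c(t).
\end{equation}
In particular each $S_{f,f}$, and by polarization each $S_{f,g}$, is a finite measure on $U$.

Consider on $(0,T)\times U$ the measures $1_{U'}|S_{f,f}|\,dt$, where $U'$ is open and $|\nabla f|\le1$ on $U'$. By \eqref{eq:disjoint} and inner regularity, the supremum of finitely many of them has time marginal at most $16c(t)\,dt$. So the whole family has a least upper bound $\bar\mu=\bar\mu_t\,dt$, which is finite. Since $\lip f$ is upper semicontinuous, $|S_{f,f}|\le(\lip f)^2\bar\mu$. Polarizing with $\theta f\pm g/\theta$ and optimizing over rational $\theta$ gives $|S_{f,g}|\le2\lip f\lip g\,\bar\mu$.

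The form $\mathcal B$ of $\chi\bb$ differs from $S_{f,g}(\chi)$ by at most $3\int|\bb||\nabla\chi||\nabla f||\nabla g|\,d\mm$. We can therefore take $\mu=2|\chi|\bar\mu+|\chi||\Div\bb|+3|\bb||\nabla\chi|\mm$.
\end{proof}

\subsection{The two-point estimate}

\begin{proposition}\label{prop:two}
Let $\bb$ be the compactly supported field given by Lemma~\ref{lem:measure}. For a.e.\ $t$, all $o$ in a bounded set and all $r\le1$,
\begin{equation}\label{eq:two}
\int_{B_r(o)}\int_{B_r(o)}|L_t|\,d\mm\,d\mm\le Cr^2\,\mm(B_r(o))\,\mu_t\big(\Reg\cap B_{2r}(o)\big).
\end{equation}
\end{proposition}

\begin{proof}
We omit $t$, write $B=B_r(o)$, and let $\eps\le r^2$ tend to $0$ along a sequence. Define $L^\eps$ like $L$, with $-4\eps\log p_\eps$ in place of $d^2$. By \eqref{eq:gauss}, \eqref{eq:ham} and \eqref{eq:weak}, $L^\eps\rightharpoonup L$ in $L^1(B\times B)$.

\emph{Step 1: interpolation.} For $0<\sigma\le\eps/2$ put $f_\sigma=p^x_\sigma$, $g_\sigma=p^y_{\eps-\sigma}$ and
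\[
q_\sigma(x,y,z):=\frac{f_\sigma(z)g_\sigma(z)}{p_\eps(x,y)},\qquad F_{x,y}(\sigma):=\int f_\sigma\,dg_\sigma(\bb)\,d\mm.
\]
As $\sigma\downarrow0$, $F_{x,y}(\sigma)\to dp^y_\eps(\bb)(x)$ in $L^1$ with respect to $x$. Moreover
\[
F_{x,y}'=\mathcal B(f_\sigma,g_\sigma)+\int f_\sigma\Delta g_\sigma\,d(\Div\bb),\qquad (F_{x,y}+F_{y,x})(\eps/2)=-\int f_{\eps/2}\,g_{\eps/2}\,d(\Div\bb).
\]
By \eqref{eq:measure}, \eqref{eq:ham} and Fubini's theorem, for a.e.\ $(t,x,y)$ we obtain
\begin{equation}\label{eq:Leps}
|L^\eps(x,y)|\le C\int\big[k_\eps(x,y,z)+k_\eps(y,x,z)\big]\,d\mu(z),
\end{equation}
where
\[
k_\eps(x,y,z):=\eps q_{\eps/2}+\eps\int_0^{\eps/2}q_\sigma\Big[\Big(\frac1{\sqrt\sigma}+\frac{d(x,z)}\sigma\Big)\Big(\frac1{\sqrt\eps}+\frac{d(y,z)}\eps\Big)+|\partial_\sigma\log g_\sigma(z)|\Big]d\sigma.
\]
By \eqref{eq:LY}, $\partial_\tau\log p_\tau\ge-C/\tau$. Together with \eqref{eq:gauss}, this gives
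\begin{equation}\label{eq:var}
g_\sigma(z)\le Cp_\eps(y,z),\qquad\int_0^{\eps/2}|\partial_\sigma\log g_\sigma(z)|\,d\sigma\le C\Big(1+\frac{d^2(y,z)}\eps\Big).
\end{equation}

\emph{Step 2: bounds for the bridge.} We claim that, for $y\in B$ and $z\in B_{2r}(o)$,
\begin{equation}\label{eq:bridge}
\int_Bq_\sigma\,d\mm(x)\le C,\qquad\int_B\frac{d(x,z)}\sigma\,q_\sigma\,d\mm(x)\le C\Big(\frac1{\sqrt\sigma}+\frac r\eps\Big).
\end{equation}
For $\tau\in[\eps/2,\eps]$ write $p=p^y_\tau$ and $u_\tau=p+e^{-C_0/\eps}$, with $C_0$ so large that $u_\tau\le2p$ on $B$. From \eqref{eq:LY} and $p\le u$ we get
\[
(\partial_\tau+\Delta)\frac1u=\frac2{u^2}\Big(\frac{|\nabla p|^2}u-\Delta p\Big)\le\frac Cu\Big(\frac{p^2}{u^2}\,\tau|\nabla\log p|^2+\frac1\tau\Big)\le\frac C{\eps u}\qquad\text{on }X.
\]
The last inequality follows from \eqref{eq:ham} on a large ball. Outside that ball we also use \eqref{eq:gauss}, which gives $p/u\le Ce^{-d^2(y,\cdot)/(10\tau)}$. Thus the logarithmic derivative of $s\mapsto\sfP_s(1/u_{\eps-\sigma+s})(z)$ on $(0,\sigma)$ is at most $C/\eps$. Hence $\sfP_\sigma(1/u_\eps)(z)\le C/g_\sigma(z)$, which gives the first bound.

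By \eqref{eq:ham}, $\log p^y_\eps$ is $Cr/\eps$-Lipschitz on $B_{2r}(o)$. So \eqref{eq:var} yields $q_\sigma\le Cp_\sigma(x,z)e^{Crd(x,z)/\eps}$. If $C_1$ is large, on the set $\{d(x,z)>C_1\sigma r/\eps\}$ this is at most $C\mm(B_{\sqrt\sigma}(z))^{-1}e^{-d^2(x,z)/(10\sigma)}$. That set therefore contributes at most $C/\sqrt\sigma$ to the second integral. Its complement contributes at most $Cr/\eps$, by the first bound. This proves \eqref{eq:bridge}.

From \eqref{eq:var} and \eqref{eq:bridge} we deduce
\begin{equation}\label{eq:near}
\int_Bk_\eps(x,y,z)\,d\mm(x)\le Cr^2\qquad\text{for }y\in B,\ z\in B_{2r}(o).
\end{equation}

\emph{Step 3: removal of the singular set.} Let $F$ be a compact subset of $\operatorname{supp}\mu\setminus(\Reg\cap B_{2r}(o))$ which contains $\operatorname{supp}\mu\setminus B_{2r}(o)$. For a.e.\ $(x,y)\in B\times B$ the unique geodesic from $x$ to $y$ avoids $F$. So there is $e_0>0$ such that, for $z\in F$, both $d(x,z)$ and $d(x,z)+d(z,y)-d(x,y)$ are at least $e_0$. In particular
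\[
\frac{d^2(x,z)}\sigma+\frac{d^2(z,y)}{\eps-\sigma}\ge\frac{(d(x,y)+e_0)^2}\eps.
\]
Using \eqref{eq:gauss} with $\delta$ small, we find $q_\sigma\le C'e^{-c'/\sigma}$ on $F$, with $C',c'>0$ depending on $(x,y)$ and $F$. By \eqref{eq:var}, the contribution of $F$ to \eqref{eq:Leps} tends to $0$ for a.e.\ $(x,y)$.

By \eqref{eq:near}, the remaining contribution has integral over $B\times B$ at most $Cr^2\mm(B)\mu(X\setminus F)$. Egorov's theorem and weak lower semicontinuity give the same bound for $\iint_{B\times B}|L|$. By inner regularity, $\mu(X\setminus F)$ can be made arbitrarily close to $\mu(\Reg\cap B_{2r}(o))$.
\end{proof}

\section{Non-branching of trajectories}\label{sec:branch}

We say that $\bb$ is \emph{non-branching} if the following holds. Whenever $\Pi$ is a finite measure on pairs of curves $(\gamma,\gamma')$, whose two marginals are regular plans and which is concentrated on $\{\gamma_0=\gamma'_0\}$, then $\Pi$ is concentrated on $\{\gamma=\gamma'\}$.

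\begin{theorem}[Non-branching]\label{thm:branch}
In an $\RCD(K,N)$ space with $N<\infty$, every family of derivations with bounded deformation is non-branching.
\end{theorem}

We reduce this statement to the following known one.

\begin{theorem}[Bianchini--Bonicatto \cite{BB}]\label{thm:BB}
Every compactly supported vector field $v\in L^1((0,T);BV(\R^n;\R^n))$ is non-branching.
\end{theorem}

In the language of \cite{BB}, every Lagrangian representation of $(1,v)\Leb^{1+n}$ is \emph{untangled}. This means that it is concentrated on a set of characteristics, any two of which either do not meet at interior times or coincide on their common interval of definition. To obtain the form stated above, extend $v$ by $0$ and the curves by constants to negative times. Normalize the sum of the marginals of $\Pi$ so that its density $\rho$ is at most $1$, and add a Lagrangian representation of $(1-\rho)(1,v)$. See also \cite{ABRV}.

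\begin{proposition}[Blow-up]\label{prop:blow}
Suppose that $\bb$ has bounded deformation and is not non-branching. Then there are an interval $I$ and a compactly supported $v\in L^\infty(I;BD(\R^n))$ which is not non-branching. If $X=\R^n$ and $\bb\in L^1_t(BD_{loc})$, one can take $v\in L^\infty(I;BV(\R^n;\R^n))$.
\end{proposition}

Theorem~\ref{thm:branch} follows by applying Proposition~\ref{prop:blow} first to $\bb$ and then to $v$, and invoking Theorem~\ref{thm:BB}. The rest of this section proves the proposition. We refer to the hypotheses of its last sentence as \emph{the Euclidean case}.

\subsection{Typical curves}

Let $\Pi$ witness branching. By restriction we may assume that $\Pi\neq0$, that all curves lie in a compact set $Z$, and that $\max_td(\gamma_t,\gamma'_t)>\theta_0>0$ for all pairs. We multiply $\bb$ by a cut-off equal to $1$ near $Z$, so that Proposition~\ref{prop:two} applies.

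From now on $\nu_t:=|\Div\bb_t|$, and $\mu_t$ denotes the \emph{restriction to $\Reg$} of the measure of Lemma~\ref{lem:measure}. In the Euclidean case we enlarge $\mu$ so that $E\bb=\Theta\mu$ with $|\Theta|\le1$. Constants may depend on $\bb$ and $\Pi$, but not on the small scale $r$. Define
\begin{align*}
\lambda_r(t,x)&:=1+\frac1{\mm(B_r(x))}\int e^{-d(x,z)/r}\,d\mu_t(z),\\
\kappa_r(t,x)&:=\frac1{\mm(B_r(x))}\Big(\frac1{r^2}\int_{B_{12r}(x)}|L_t(x,y)|\,d\mm(y)+\nu_t(B_{12r}(x))\Big).
\end{align*}
Doubling, \eqref{eq:two} and a covering of $Z$ by balls of radius $r$ give
\begin{gather}
\int_0^T\!\!\int_Z(\lambda_r+\kappa_r)\,d\mm\,dt\le C,\qquad\lambda_r(t,x)\le C\lambda_r(t,x')\quad\text{if }d(x,x')\le3r,\label{eq:clock}\\
\int_{B_{12r}(x)}\int_{B_{12r}(x)}|L_t|\,d\mm\,d\mm\le Cr^2\,\mm(B_r(x))^2\,\lambda_r(t,x).\label{eq:Lclock}
\end{gather}

Fix a bounded distance which metrizes pointed measured Gromov--Hausdorff convergence. Let $\delta_r(t,x)$ be the distance of $(X,d/r,\mm/\mm(B_r(x)),x)$ from $\R^n$. In the Euclidean case we set instead
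\[
\delta_r(t,x):=\frac1{r^n\lambda_r(t,x)}\min_{|\bar\Theta|\le1}\int e^{-|x-z|/r}\,|\Theta(t,z)-\bar\Theta|\,d\mu_t(z),
\]
where $\bar\Theta$ ranges over constant symmetric matrices. In both cases
\begin{equation}\label{eq:delta}
\lim_{r\downarrow0}\int_0^T\!\!\int_Z\delta_r\lambda_r\,d\mm\,dt=0.
\end{equation}
In the general case, if $z\in\Reg$ and $k$ is fixed, then $\delta_r\to0$ uniformly on $B_{kr}(z)$. Since $\mm$ and $\mu_t$ are concentrated on $\Reg$, \eqref{eq:delta} follows from Fubini's theorem and dominated convergence. In the Euclidean case it follows by approximating $\Theta$ in $L^1(\mu)$ with continuous functions.

We call a curve $\gamma$ \emph{typical} at scale $r$ if
\begin{equation}\label{eq:typical}
\int_0^T\Big(\lambda_r+\sum_{k\ge0}2^{-k/2}\kappa_{2^{-k}r}\Big)(t,\gamma_t)\,dt\le M,\qquad\int_0^T(\delta_r\lambda_r)(t,\gamma_t)\,dt\le\eps_r^2.
\end{equation}
By \eqref{eq:clock}, \eqref{eq:delta} and Markov's inequality, we can fix $M$ and $\eps_r\to0$ so that, for small $r$, the pairs of typical curves carry at least half of the mass of $\Pi$.

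\begin{lemma}[Slow variation of distances]\label{lem:slow}
There is a modulus of continuity $\omega$, independent of $r$, with the following property. If $\gamma,\tilde\gamma$ are typical and $d(\gamma_t,\tilde\gamma_t)\le3r$ on an interval $J$, then
\[
\operatorname*{osc}_{t\in J}\frac{d(\gamma_t,\tilde\gamma_t)}r\le\omega\Big(\int_J\lambda_r(t,\gamma_t)\,dt\Big).
\]
\end{lemma}

\begin{proof}
Fix a smooth $\varphi\ge0$, positive on $[0,1]$ and null on $[4,\infty)$, with $\int_{\R^n}\varphi(|y|^2)\,dy=1$. For $\rho=2^{-k}r$ put
\[
V_\gamma^\rho(t):=\int\varphi\Big(\frac{d^2(x,\gamma_t)}{\rho^2}\Big)d\mm(x),\qquad w(t,x):=\frac1{V^\rho_\gamma(t)}\,\varphi\Big(\frac{d^2(x,\gamma_t)}{\rho^2}\Big).
\]
By doubling, $V_\gamma^\rho(t)$ is comparable to $\mm(B_\rho(\gamma_t))$. By \eqref{eq:ibp},
\begin{equation}\label{eq:vol}
\big|(\log V^\rho_\gamma)'(t)\big|\le C\kappa_\rho(t,\gamma_t).
\end{equation}
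Also by \eqref{eq:ibp}, the measure $\varsigma_t:=Dw\,\mm+w\Div\bb_t$ has total mass zero and total variation at most $C\kappa_\rho(t,\gamma_t)$. Define $\tilde w$ and $\tilde\varsigma$ in the same way from $\tilde\gamma$.

The function $F(t):=\iint d^2(x,y)\,w(t,x)\tilde w(t,y)\,d\mm\,d\mm$ satisfies
\[
F'=\iint L_t\,w\tilde w\,d\mm\,d\mm+\iint\big[d^2(x,y)-d^2(\gamma_t,\tilde\gamma_t)\big]\,d\big(\varsigma_t\otimes\tilde w\mm+w\mm\otimes\tilde\varsigma_t\big).
\]
For $t\in J$ the term in square brackets is at most $C\rho r$ in modulus on the supports of these measures. In particular $|F-d^2(\gamma_t,\tilde\gamma_t)|\le C\rho r$. The first integral is at most $C_kr^2\lambda_r(t,\gamma_t)$ in modulus, by \eqref{eq:Lclock}. Using \eqref{eq:typical}, we get for every $k$
\[
\operatorname*{osc}_{t\in J}\frac{d^2(\gamma_t,\tilde\gamma_t)}{r^2}\le C2^{-k/2}(1+M)+C_k\int_J\lambda_r(t,\gamma_t)\,dt.
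\]
It remains to take the infimum over $k$.
\end{proof}

\begin{lemma}[Tubes]\label{lem:tube}
There is $c_0>0$ such that, for every small $r$, there is a nonempty Borel set $\Tube$ of pairs of typical curves with the following properties. The first components of any two pairs in $\Tube$ stay within distance $r$ on $[0,T]$, and $\Pi(\Tube)\ge c_0\,\mm(B_r(\gamma_0))$ for all $(\gamma,\gamma')\in\Tube$.
\end{lemma}

\begin{proof}
Cover $Z$ by balls $B_{r/8}(z_i)$ with $\sum_i\mm(B_r(z_i))\le C$. For some $i$, the set $\Tube_0$ of typical pairs starting in $B_{r/8}(z_i)$ has measure at least $\mm(B_r(z_i))/C$. Put $t_0=0$ and choose $\tau_0>0$ with $\omega(\tau_0)<1/4$.

Suppose that at time $t_k<T$ the first components of $\Tube_k$ lie in a ball of radius $r/8$. Pick one of them, $c^k$. Let $t_{k+1}$ be the time at which $\int_{t_k}^t\lambda_r(s,c^k_s)\,ds$ reaches $\tau_0$, or $T$ if there is no such time. By Lemma~\ref{lem:slow} and continuity, all first components of $\Tube_k$ stay within $r/2$ of $c^k$ on $[t_k,t_{k+1}]$. By doubling, there is $\Tube_{k+1}\subset\Tube_k$ with $\Pi(\Tube_{k+1})\ge\Pi(\Tube_k)/C$ whose first components lie in a ball of radius $r/8$ at time $t_{k+1}$.

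By \eqref{eq:clock}, each completed step contributes at least $\tau_0/C$ to $\int\lambda_r(t,\gamma_t)\,dt$, for every remaining first component $\gamma$. So the construction reaches time $T$ in at most $1+CM/\tau_0$ steps, and we take for $\Tube$ the last set.
\end{proof}

\subsection{A rigidity lemma}

The next lemma is needed only in the Euclidean case. It is a form of the classification of $BD$ maps with constant polar, see \cite{DPR}. We include a proof because we need a constant independent of the polar.

\begin{lemma}\label{lem:rigid}
Let $w\in BD_{loc}(\R^n)$ satisfy $Ew=\bar\Theta\sigma$ on $\R^n$, where $\sigma\ge0$ is a Radon measure and $\bar\Theta$ is a constant symmetric matrix with $|\bar\Theta|\le1$. Then $w\in BV_{loc}$, and $|\nabla w-\Omega\Leb^n|\le C(n)\sigma$ for a constant skew-symmetric matrix $\Omega$.
\end{lemma}

\begin{proof}
By mollification and rotation we may assume that $w,\sigma$ are smooth and $\bar\Theta=\operatorname{diag}(\theta_1,\dots,\theta_n)$. Fix $i\ne j$ and put $\phi=(\partial_jw_i-\partial_iw_j)/2$. From $\partial_k\phi=\partial_j(Ew)_{ik}-\partial_i(Ew)_{jk}$ we see that $\phi$ depends only on $(x_i,x_j)$ and that
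\[
\partial_i\phi=\theta_i\partial_j\sigma,\qquad\partial_j\phi=-\theta_j\partial_i\sigma,\qquad\theta_i\partial_j^2\sigma+\theta_j\partial_i^2\sigma=0.
\]
If $\theta_i\theta_j>0$, Liouville's theorem shows that $\sigma\ge0$ does not depend on $(x_i,x_j)$, so $\phi$ is constant. If $\theta_i\ne0=\theta_j$, then $\sigma\ge0$ is affine in $x_j$, hence independent of $x_j$, and again $\phi$ is constant. The same is clear if $\theta_i=\theta_j=0$.

Up to exchanging $i$ and $j$, the remaining case is $\theta_i=\alpha^2$, $\theta_j=-\beta^2$ with $\alpha,\beta>0$. Here $\partial_i\sigma$ and $\partial_j\sigma$ depend only on $(x_i,x_j)$. So the infimum $\sigma_*\geq 0$ of $\sigma$ over the other variables satisfies the same equations. These say that $\phi\pm\alpha\beta\sigma_*$ is constant in the direction $(\beta,\mp\alpha)$. The two directions are independent and the difference of the two functions is nonnegative. Hence there is a constant $a$ with $\phi-\alpha\beta\sigma_*\le a\le\phi+\alpha\beta\sigma_*$ everywhere, and $|\phi-a|\le\sigma$.
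\end{proof}

\subsection{Proof of Proposition~\ref{prop:blow}}

Let $r=r_j\downarrow0$ with $r_j<\theta_0$. We pass to subsequences freely and usually omit $j$. Take $\Tube$ from Lemma~\ref{lem:tube} and fix the first component $c$ of a pair in $\Tube$. Let $\hat\Pi$ be the normalized restriction of $\Pi$ to $\Tube$, and let $\tau$ be its first marginal.

\smallskip
\emph{Step 1: rescaling.} We use as new time variable
\[
s=\int_0^t\lambda_r(t',c_{t'})\,dt'\le M.
\]
From now on $D$ and all time derivatives refer to $s$. We put
\[
\hat d=\frac dr,\qquad\hm=\frac{\mm}{V^r_c},\qquad\hat L=\frac L{r^2\lambda_r(t,c_t)},\qquad\hat\nu=\frac\nu{V^r_c\,\lambda_r(t,c_t)},
\]
and we write $\hat B_R$ for the $\hat d$-ball of radius $R$ centred at $c_s$. The following facts hold with constants independent of $j$.
\begin{enumerate}[(a)]
\item The laws of $\gamma_s$ and $\gamma_s'$ under $\hat\Pi$ are at most $C\hm$. Indeed $V_c^r(t)\le CV_c^r(0)\le C\Pi(\Tube)$, by \eqref{eq:vol}, \eqref{eq:typical} and Lemma~\ref{lem:tube}.
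\item For a.e.\ $s$, $\iint_{\hat B_{12}\times\hat B_{12}}|\hat L|\,d\hm\,d\hm\le C$. This is \eqref{eq:Lclock}.
\item The functions $\int_{\hat B_{12}}|\hat L(c_s,\cdot)|\,d\hm$, $\hat\nu(\hat B_{12})$ and $|(\log V_c^r)'|$ have bounded integrals in $s$. This follows from \eqref{eq:typical} and \eqref{eq:vol}.
\end{enumerate}

Call $s$ \emph{good} if $\delta_r(t,c_t)\le\eps_r$, and \emph{bad} otherwise. By \eqref{eq:typical}, the bad times have measure at most $\eps_r$. At a good time there is a Borel map $\iota_s:\hat B_{12}\to\R^n$ with $\iota_s(c_s)=0$, which distorts distances by $o(1)$ and sends $\hm$ to a measure weakly $o(1)$-close to $\Leb^n$ on $B_{12}\subset\R^n$. Here and below $o(1)$ is uniform over good times.

Fix $\rho\in(0,1/4)$. For $j$ large and $s$ good, balls of $\hat d$-radius $3\rho$ centred in $\hat B_{11}$ have $\hm$-measure at most $C\rho^n$. Applying \eqref{eq:two} to a family of such balls with bounded overlap, we get
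\begin{equation}\label{eq:small}
\iint_{\{x\in\hat B_{11},\ \hat d(x,y)<2\rho\}}|\hat L(x,y)|\,d\hm\,d\hm\le C\rho^{n+2},
\end{equation}
with $C$ independent of $\rho$.

\smallskip
\emph{Step 2: a moving frame.} Let $I$ be an interval, independent of $j$ and contained in the range of $s$. For $j$ large it contains a good time $\bar s$. At good times put $\bar\iota_s=\int\iota_s(p_s)\,d\tau(p)$, and let $\zeta(p):=\iota_{\bar s}(p_{\bar s})-\bar\iota_{\bar s}$. For $s\in I$ define
\begin{align*}
\Phi_s(x)&:=-\frac12\iint\big[\hat d^2(x,p_s)-\hat d^2(q_s,p_s)\big]\zeta(p)\,d\tau(p)\,d\tau(q),\\
G_s&:=-\frac12\iint\hat d^2(p_s,q_s)\,\zeta(p)\otimes\zeta(q)\,d\tau(p)\,d\tau(q).
\end{align*}
Since $\int\zeta\,d\tau=0$, expanding the squares shows that at good times
\[
\Phi_s=N_s(\iota_s-\bar\iota_s)+o(1)\ \text{ on }\hat B_{12},\qquad G_s=N_sN_s^T+o(1),
\]
where $N_s:=\int\zeta(p)\otimes(\iota_s(p_s)-\bar\iota_s)\,d\tau(p)$.

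The matrix $N_{\bar s}$ is the covariance of a probability measure which, by (a), is asymptotically bounded by $C\Leb^n$. Hence $G_{\bar s}\ge2c_1\mathrm{Id}$ for some $c_1>0$. By \eqref{eq:chain}, (a) and (b), $|G'_s|\le C$. Neither constant depends on $I$. So there is $s_*>0$ such that $G_s\ge c_1\mathrm{Id}$ on $I$ whenever $|I|\le s_*$. In this case we define
\[
\Psi_s:=G_s^{-1/2}\Phi_s,\qquad W:=D\Psi.
\]
The map $\Psi$ is admissible, and it is bounded and Lipschitz on $\hat B_{12}$, uniformly in $j$ and $s$. By (a) and (b),
\begin{equation}\label{eq:W}
\int_{\hat B_{12}}|W|\,d\hm\le C\qquad\text{for a.e.\ }s\in I.
\end{equation}
At good times $\Psi_s=O_s(\iota_s-\bar\iota_s)+o(1)$ on $\hat B_{12}$, with $O_s$ orthogonal and $|\bar\iota_s|\le1+o(1)$.

Let $\chi$ be a smooth function of $\hat d^2(\cdot,c_s)$, equal to $1$ on $\hat B_{10}$ and to $0$ outside $\hat B_{11}$. Then, at good times, $(\Psi_s)_\#(\chi\hm)$ converges to $\Leb^n$ on $B_8$.

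\smallskip
\emph{Step 3: choice of the interval.} For $(\gamma,\gamma')\in\Tube$ let $R(s)=\min\{\hat d(\gamma_s,\gamma'_s),1\}$, extended to $[0,M]$ by its final value. By Lemma~\ref{lem:slow} and \eqref{eq:clock}, these functions are equicontinuous, uniformly in $j$. Their laws under $\hat\Pi$ therefore converge to a probability on $C([0,M])$, concentrated on functions with $R(0)=0$ and $\max R=1$.

Looking at the time $\inf\{s:R(s)>0\}$, we find rationals $0\le s_0<s_1\le s_0+s_*$ and $\theta>0$ such that the event
\[
R(s_0)=0,\qquad R(s_1)>\theta,\qquad\max_{[0,s_1]}R<1
\]
has positive probability in the limit. By the portmanteau theorem and a diagonal argument, there are sets $\Tube'\subset\Tube$ with $\hat\Pi(\Tube')\ge1/C$ on which
\begin{equation}\label{eq:window}
\hat d(\gamma_{s_0},\gamma'_{s_0})=o(1),\qquad\hat d(\gamma_{s_1},\gamma'_{s_1})>\theta,\qquad\hat d(\gamma_s,\gamma'_s)<1\ \text{ for }s\le s_1.
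\end{equation}
Since $\max R=1$, the interval $I:=[s_0,s_1]$ lies in the range of $s$. We use the frame of Step~2 on $I$. Let $\Pi'$ be the normalized restriction of $\Pi$ to $\Tube'$. It satisfies (a), and its curves stay in $\hat B_2$ on $I$.

\smallskip
\emph{Step 4: an integration by parts.} Put $e(x,y):=|\Psi x-\Psi y|^2-\hat d^2(x,y)$. Its derivative along the motion of both points is
\[
De(x,y)=2(\Psi x-\Psi y)\cdot(W(x)-W(y))-\hat L(x,y).
\]
Let $A$ denote a smooth function vanishing for $s$ near $s_0$ and $s_1$. We claim that
\begin{align}
\int_I\iint A(s,\Psi x,\Psi y)\,\chi(x)\chi(y)\,De(x,y)\,d\hm(x)\,d\hm(y)\,ds&\to0,\label{eq:key1}\\
\int_I\iint A(s,\Psi\gamma_s,\Psi\gamma'_s,\Psi y)\,\chi(y)\,De(\gamma_s,y)\,d\hm(y)\,d\Pi'\,ds&\to0.\label{eq:key2}
\end{align}
Choose $\alpha_j\to0$ such that $|e|<\alpha_j$ on $\hat B_{12}\times\hat B_{12}$ at good times. Let $\beta\in C^1(\R)$ satisfy $\beta(z)=z$ for $|z|\le\alpha_j$, $|\beta|\le2\alpha_j$ and $|\beta'|\le1$.

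Replacing $De$ by $D\beta(e)=\beta'(e)De$ changes nothing at good times. At bad times the inner integrals are bounded, by (a), (b) and \eqref{eq:W}. So the replacement costs $O(\eps_r)$. We then integrate by parts, using \eqref{eq:chain} along $\gamma,\gamma'$ and \eqref{eq:ibp} in the variables integrated against $\hm$. Each resulting term is the integral of $\beta(e)$ against a measure of bounded mass. Indeed the derivatives of $A$ are controlled by (a) and \eqref{eq:W}, while $D\chi$, the divergence and the derivative of $V_c^r$ are controlled by (c). These terms are $O(\alpha_j)$, and the claim follows.

\smallskip
\emph{Step 5: the limit vector field.} By \eqref{eq:W}, the vector measures $(\Psi_s)_\#(W\chi\hm)\,ds$ converge weakly to some $v_s\,ds$ with $|v_s|(\R^n)\le C$.

Let $F\in C_c^\infty((s_0,s_1)\times B_7)$ and let $\vartheta\in C^\infty_c(B_1)$ be even. In \eqref{eq:key1} we take
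\[
A(s,x,y)=\rho^{-n-2}F\Big(s,\frac{x+y}2\Big)\vartheta\Big(\frac{x-y}\rho\Big).
\]
Bad times are negligible as $j\to\infty$. At good times the term containing $\hat L$ is bounded by \eqref{eq:small}. The two terms containing $W$ are equal by symmetry, and in each of them the other variable is asymptotically distributed as $\Leb^n$. We obtain
\[
\Big|\int_I\int\Big[\int\frac z\rho\,F\Big(s,x-\frac{\rho z}2\Big)\vartheta(z)\,dz\Big]\cdot dv_s(x)\,ds\Big|\le C\|\vartheta\|_\infty\int_I\|F(s,\cdot)\|_\infty\,ds.
\]
As $\rho\downarrow0$ the term in square brackets converges uniformly to $-\frac12Q\nabla F$, where $Q=\int z\otimes z\,\vartheta(z)\,dz$. Every symmetric matrix $Q$ arises in this way. Hence $Ev_s$ is a measure on $B_7$ with mass bounded uniformly in $s$. A distribution with this property is a function \cite{TS}, so $v\in L^\infty(I;BD(B_7))$.

\smallskip
\emph{Step 6: the limit trajectories.} Let $\varpi^j_s$ be the law of $(\xi,\xi'):=(\Psi_s\gamma_s,\Psi_s\gamma'_s)$ under $\Pi'$. By \eqref{eq:chain}, it solves a continuity equation in $\R^{2n}$ whose flux is the image of $(W(\gamma_s),W(\gamma'_s))\Pi'$. By (a) and \eqref{eq:W}, the flux has bounded mass for a.e.\ $s$. So $\varpi^j_s$ converges, uniformly in $s$, to a curve $\varpi_s$ which is Lipschitz for the $1$-Wasserstein distance. The fluxes converge to measures $(J,J')$ on $I\times\R^{2n}$.

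Using good times and continuity, we see that $\varpi_s$ is supported in $\overline B_3\times\overline B_3$ and has marginals at most $C\Leb^n$. By \eqref{eq:window} and the Lipschitz bound on $\Psi$, the measure $\varpi_{s_0}$ is concentrated on the diagonal. By \eqref{eq:window} and the equicontinuity of $R$, we have $|\xi-\xi'|\ge\theta/2$ at good times near $s_1$, for $j$ large. Hence $\varpi_{s_1}$ gives no mass to the diagonal.

To identify $J$, choose $\vartheta$ radial with $\int z\otimes z\,\vartheta\,dz=\mathrm{Id}$. Put $h_\rho(z)=\rho^{-n-2}z\,\vartheta(z/\rho)$ and $K_\rho(z)=h_\rho(z)\otimes z$, so that $\int K_\rho=\mathrm{Id}$. We use \eqref{eq:key2} with $A=F(s,\xi,\xi')\cdot h_\rho(\xi-y)$, where $F$ is now a vector-valued test function.

Since $|h_\rho|\le C\rho^{-n-1}$, the term containing $\hat L$ is asymptotically at most $C\rho\|F\|_\infty$, by (a) and \eqref{eq:small}. In the term containing $W(\gamma_s)$, we have $\int K_\rho(\xi-\Psi y)\chi(y)\,d\hm(y)\to\mathrm{Id}$ at good times. In the term containing $W(y)$ we can pass to the limit because $\varpi_s^j$ converges uniformly in $s$. Thus
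\[
\Big|\int F\cdot dJ-\int_I\int F(s,\xi,\xi')\cdot(K_\rho*v_s)(\xi)\,d\varpi_s\,ds\Big|\le C\rho\|F\|_\infty.
\]
As $\rho\downarrow0$, $K_\rho*v\to v$ in $L^1(I\times B_6)$. Since $\varpi_s$ has bounded marginals, we conclude that $J=v_s(\xi)\,\varpi_s\,ds$. In the same way $J'=v_s(\xi')\,\varpi_s\,ds$.

We now multiply $v$ by a cut-off in $C^\infty_c(B_7)$ equal to $1$ on $B_4$. The superposition principle \cite[Thm.~7.1]{AT} represents $(\varpi_s)$ by a measure on pairs of integral curves of $v$. Its marginals are regular plans, and its pairs coincide at time $s_0$ and differ at time $s_1$. This proves the first assertion.

\smallskip
\emph{Step 7: the Euclidean case.} Here the formulas of Step~2 are exact at all times. We have $\Psi_s(x)=O_s(x-\bar p_s)/r$, with $O_s$ orthogonal and $\bar p_s=\int p_s\,d\tau$, and $(\Psi_s)_\#\hm=\Leb^n$. The field $w^j_s:=W\circ\Psi_s^{-1}$ is defined on all of $\R^n$. It is the sum of a rotated and rescaled copy of $\bb_t$ and of an infinitesimal rigid motion. On $I\times B_7$ it converges weakly to the field $v$ of Step~5.

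By \eqref{eq:W}, $\|w^j_s\|_{L^1(B_8)}\le C$. By the definitions of $\lambda_r$ and $\delta_r$, we can write $Ew^j_s=\Theta^j_s\sigma^j_s$ with $|\Theta^j_s|\le1$, $\sigma_s^j\ge0$ and
\[
\int e^{-|x|}\,d\sigma^j_s\le C,\qquad\min_{|\bar\Theta|\le1}\int e^{-|x|}\,|\Theta^j_s-\bar\Theta|\,d\sigma^j_s=o(1)\quad\text{at good times}.
\]
Along any sequence of good times, $w^j_s$ is therefore bounded in $BD_{loc}(\R^n)$, hence precompact in $L^1_{loc}$ \cite{TS}. Every limit satisfies the hypothesis of Lemma~\ref{lem:rigid}, with $\int e^{-|x|}d\sigma\le C$. The $L^1$ bound controls the matrix $\Omega$. So every limit belongs to $\mathcal K:=\{w:\|w\|_{BV(B_7)}\le C_2\}$, for a fixed constant $C_2$.

It follows that $\int_I\operatorname{dist}_{L^1(B_7)}(w^j_s,\mathcal K)\,ds\to0$. The set $\mathcal K$ is convex and compact in $L^1(B_7)$, so it contains the average of $v_s$ over any subinterval of $I$. Thus $v_s\in\mathcal K$ for a.e.\ $s$, and the proof is complete. \qed

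\begin{remark}
If $X=\R^n$ and $\Div\bb=0$, then the fields $w^j_s$ are divergence free, and so is $v$ in $B_7$. In this case Ambrosio's theorem \cite{Am} can be used in place of Theorem~\ref{thm:BB}.
\end{remark}

\section{Regular Lagrangian flows and the continuity equation}\label{sec:flows}

\begin{theorem}[Well posedness]\label{thm:main}
Let $(X,d,\mm)$ be an $\RCD(K,N)$ space with $N<\infty$. Let $\bb$ have bounded deformation, with $|\bb|\in L^1_t(L^1_x+L^\infty_x)$.
\begin{enumerate}[(i)]
\item There is at most one regular Lagrangian flow. For each initial datum, the continuity equation has at most one nonnegative bounded solution.
\item If $\Div\bb_t\ge-\ell(t)\mm$ for some nonnegative $\ell\in L^1(0,T)$, then the regular Lagrangian flow $\XX$ exists and $\XX(t,\cdot)_\#\mm\le\exp(\int_0^t\ell)\,\mm$.
\item If, in addition, $\Div\bb_t\ll\mm$ for a.e.\ $t$, then for every $\bar u\in L^\infty(\mm)$ the density of $\XX(t,\cdot)_\#(\bar u\mm)$ is the only bounded solution with initial datum $\bar u$.
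\end{enumerate}
\end{theorem}

We need a superposition principle with sources. It is a version of Smirnov's theorem \cite{Sm}, and it follows quickly from the homogeneous case.

\begin{lemma}\label{lem:super}
Let $u\ge0$ be a bounded, weakly continuous, compactly supported solution to $\partial_tu+\Div(u\bb)=f^+-f^-$. Here $f^\pm=f^\pm_t\,dt$ are finite nonnegative measures with compact support. Then there is a finite measure $\eta$ on solutions $\gamma:[t^-,t^+]\to X$ to the ODE, with $[t^-,t^+]\subset[0,T]$ depending on $\gamma$, such that:
\begin{itemize}
\item for every $t$, the law of $\gamma_t$ on $\{t^-\le t\le t^+\}$ is $u_t\mm$;
\item the birth point $(t^-,\gamma_{t^-})$ has law $\delta_0\otimes u_0\mm+f^+$;
\item on $\{t^+<T\}$, the death point $(t^+,\gamma_{t^+})$ has law $f^-$.
\end{itemize}
\end{lemma}

\begin{proof}
On $X\times\R$ consider the sum of $u_t\mm\otimes\delta_0$ and the image of $1_{\{s>t\}}f^++1_{\{s<t\}}f^-$ under $(s,x)\mapsto(x,t-s)$. It solves the homogeneous continuity equation with velocity $(\bb,0)$ on $\{z=0\}$ and $(0,1)$ on $\{z\neq0\}$.

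Choose a countable subset of $\Alg$ whose equi-Lipschitz uniform limits give all of $\Alg$. Together with $z$, it embeds the compact support of our measures in $\R^\infty$, where we apply \cite[Thm.~7.1]{AT}. By \eqref{eq:weak} and Mazur's lemma, the ODE extends from the countable set to $\Alg$.

Along the resulting curves $z'=1_{\{z\ne0\}}$ and $-T\le z(0)\le0$. So $\{z=0\}$ is a nonempty closed interval $[t^-,t^+]$, before and after which the $X$-component is constant. The marginals at times $0$ and $T$ give the laws of the birth and death points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $o\in X$, write $B_j=B_j(o)$, and let $\chi_j\in\Alg$ satisfy $0\le\chi_j\le1$ and $\chi_j=1$ on $B_j$. Write $|\bb|\le g_1(t,x)+g_2(t)$ with $g_1$ and $g_2$ integrable. A curve which meets both $B_k$ and $X\setminus B_j$ has length at least $j-k$. So, for $\eta$ as in Lemma~\ref{lem:super} and $j$ large,
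\begin{equation}\label{eq:escape}
\eta\big(\gamma\text{ meets }B_k\text{ and }X\setminus B_j\big)\le\frac{\|u\|_\infty\|g_1\|_1}{j-k-\|g_2\|_1}.
\end{equation}

\emph{Uniqueness of the flow.} Given two flows $\XX$ and $\XX'$, apply Theorem~\ref{thm:branch} to the image of $1_{B_k}\mm$ under $x\mapsto(\XX(\cdot,x),\XX'(\cdot,x))$.

\emph{Existence of the flow.} Put $w(t)=\exp(\int_0^t\ell)$. We apply Lemma~\ref{lem:super} to $\chi_jw$, with
\[
f^+=\chi_jw\,(\ell\mm+\Div\bb)+w\,(d\chi_j(\bb))^+\mm,\qquad f^-=w\,(d\chi_j(\bb))^-\mm.
\]
No curve dies in $B_j$. The curves defined on all of $[0,T]$ form a regular plan $\pi_j$ with time marginals at most $w(t)\mm$. Its initial density $\theta_j\le1$ tends to $1$ in $L^1_{loc}$, by \eqref{eq:escape}.

Let $\pi=\sum a_j\pi_j$, with $a_j>0$ so small that $\pi$ is a regular plan. Apply Theorem~\ref{thm:branch} to two copies of $\pi$ which are independent given the initial point. It follows that $\pi$ is induced by a map $x\mapsto\XX(\cdot,x)$, defined $\mm$-a.e. Letting $j\to\infty$ in $\XX(t,\cdot)_\#(\theta_j\mm)\le w(t)\mm$ proves (ii). Clearly $\XX(t,\cdot)_\#(\bar u\mm)$ is then a bounded solution.

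\emph{Uniqueness for the continuity equation.} Let $u^1,u^2\ge0$ be bounded solutions to $\partial_tu+\Div(u\bb)=f$ with the same initial datum. Assume that $f=a\,u^1\in L^1_t(L^1_{loc})$ for some function $a\ge0$. We claim that $u^1=u^2$.

The case $f=0$ completes the proof of (i). For (iii), let $u$ be a bounded solution with $u_0=0$. Then the claim applies to $u^1=(1+\|u\|_\infty)w$ and $u^2=u^1+u$, with $f=u^1(\ell+\Div\bb)$, and gives $u=0$.

To prove the claim, represent $\chi_ju^i$ by $\eta^i$, with $f^+=\chi_jf+u^i(d\chi_j(\bb))^+$ and $f^-=u^i(d\chi_j(\bb))^-$. No curve dies in $B_j$ before time $T$, and the birth points in $B_j$ have the same law for $i=1,2$. We couple the curves $\gamma^1,\gamma^2$ born in $B_j$ so that they have the same birth point. We show that they coincide as long as both are defined.

For pairs born at time $0$, this follows from Theorem~\ref{thm:branch} on rational subintervals. To a pair born at $(s,x)$ with $s>0$ we attach a common past. The measure $\chi_ju^1\,dt\,\mm$ is the image of $\eta^1\otimes1_{(t^-,t^+)}ds$ under $(\gamma,s)\mapsto(s,\gamma_s)$. By disintegration we can choose a curve $\gamma^0$ through $(s,x)$, in such a way that the law of $(\gamma^0,s)$ is at most $a(s,\gamma^0_s)\,\eta^1\otimes1_{(t^-,t^+)}ds$.

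Fix $k'\in\mathbb N$ and rationals $t_0<t_1$. Restrict to the event that $t_0<s<t_1$, that $a(s,x)\le k'$, that $\gamma^0$ is defined on $[t_0,s]$, and that $\gamma^1,\gamma^2$ are defined on $[s,t_1]$. The concatenations of $\gamma^0$ with $\gamma^1$ and with $\gamma^2$ then have time marginals at most $(1+k'T)\max_i\|u^i\|_\infty\,\mm$. They agree at time $t_0$, so they coincide by Theorem~\ref{thm:branch}. Taking the union of these countably many events proves the assertion.

Consequently, if one curve of a pair is defined at time $t$ and has not left $B_j$, the same is true of the other, and they agree. Hence $\int_{B_k}|u^1_t-u^2_t|\,d\mm$ is bounded by the sum of the quantities \eqref{eq:escape} for $\eta^1$ and $\eta^2$. We conclude by letting $j\to\infty$.
\end{proof}

\section{The endpoint in the abstract setting}\label{sec:abstract}

We now work in the setting of \cite[\S2]{AT}. Thus $\V$ is the domain of a strongly local Dirichlet form with carr\'e du champ $\Gamma$, and $\V_\infty=\{f\in\V\cap L^\infty:\Gamma(f)\in L^\infty\}$. The algebra $\Alg\subset\V_\infty$ is the prescribed algebra of test functions. We assume the two hypotheses of \cite[Thm.~5.4]{AT} on the space, in their form for $p=\infty$:
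\begin{itemize}
\item[(A)] every $f\in\V_\infty$ is the limit in $\V$ of a sequence in $\Alg$ which is bounded in $\V_\infty$;
\item[(B)] $\|\nabla\sfP_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$ for $f\in L^2\cap L^\infty$ and $t\in(0,1)$.
\end{itemize}
Both hold in $\RCD(K,\infty)$ spaces, with $\Alg$ the Lipschitz functions of bounded support; for (B) see \cite[Cor.~6.3]{AT}. By (A), derivations with $|\bb|\in L^1+L^\infty$ act on $\V_\infty$. Also, elements of $\V_\infty$ can be used as test functions for solutions in $L^\infty_t(L^1_x\cap L^\infty_x)$.

\subsection{Integrable deformation}

\begin{theorem}\label{thm:L1}
Assume (A) and (B). Let $|\bb|$, $\Div\bb$ and $h\ge0$ belong to $L^1_t(L^1_x+L^\infty_x)$, and let $\Div\bb_t\ge-\ell(t)$ with $0\le\ell\in L^1(0,T)$. Suppose that, for a.e.\ $t$,
\[
\int D^{sym}\bb_t(f,f)\,d\mm\le\int h_t\,\Gamma(f)\,d\mm\qquad\text{for all }f\in\V_\infty\text{ with }\Delta f\in L^2\cap L^\infty.
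\]
Then, for each initial datum, the continuity equation has at most one weakly continuous solution in $L^\infty_t(L^1_x\cap L^\infty_x)$.
\end{theorem}

\begin{proof}
The commutator estimate of \cite{AT} uses the analyticity of $\sfP$ in $L^p$, which is not available for $p=\infty$. We regularize with the resolvent instead. Let $u_0=0$, let $\alpha\in(0,1)$, and put
\[
U_t:=(I-\alpha\Delta)^{-1}u_t=\int_0^\infty e^{-s}\sfP_{\alpha s}u_t\,ds.
\]
Then $\alpha\Delta U_t=U_t-u_t\in L^2\cap L^\infty$, and $\alpha\Gamma(U_t)\le C\|u\|_\infty^2$ by (B). Moreover
\[
\alpha\int\Gamma(U_t)\,d\mm=\int(u_t-U_t)U_t\,d\mm\to0\qquad\text{as }\alpha\downarrow0.
\]
Let $E(t):=\int u_tU_t\,d\mm\ge\int U_t^2\,d\mm$. By symmetry of the resolvent,
\[
E(t)-E(s)=\int(u_t-u_s)(U_t+U_s)\,d\mm=\int_s^t\int u_{t'}\,d(U_t+U_s)(\bb_{t'})\,d\mm\,dt'.
\]
The map $t\mapsto U_t$ is weakly continuous in $\V$ and bounded in $\V_\infty$. Summing over finer and finer partitions, we find that $E$ is absolutely continuous with $E'=2\int u\,dU(\bb)\,d\mm$. Inserting $u=U-\alpha\Delta U$ and using \eqref{eq:Dsym}, we get
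\[
E'=-\int\big(U^2+\alpha\Gamma(U)\big)\Div\bb\,d\mm+2\alpha\int D^{sym}\bb(U,U)\,d\mm\le\ell E+2\int h\,\alpha\Gamma(U)\,d\mm.
\]
The last term tends to $0$ in $L^1(0,T)$ as $\alpha\downarrow0$, by dominated convergence. Since $E(0)=0$ and $E(t)\to\|u_t\|_2^2$, Gronwall's lemma gives $u=0$.
\end{proof}

\subsection{A counterexample}

\begin{example}
Let $X$ be the union of three half-lines glued at a vertex: an incoming one $e_0=(-\infty,0]$ and two outgoing ones $e_1,e_2=[0,\infty)$. Let $\mm$ be $2\Leb^1$ on $e_0$ and $\Leb^1$ on $e_1$ and $e_2$. Let $\Gamma(f)=(f')^2$, let $\Alg$ be the compactly supported Lipschitz functions, and denote by $f_i$ the restriction of $f$ to $e_i$.

Regard the $f_i$ as functions of the distance from the vertex. Under the heat flow, the mean $\bar f=(2f_0+f_1+f_2)/4$ evolves with Neumann conditions on a half-line, and each $f_i-\bar f$ evolves with Dirichlet conditions. Hence $\|\nabla\sfP_tf\|_p\le Ct^{-1/2}\|f\|_p$ for all $p\in[1,\infty]$. So (A), (B) and all the assumptions on the space in \cite[Thm.~5.4]{AT} are satisfied.

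Let $df(\bb)=f'$, the derivative in the coordinates above. Then $|\bb|=1$, $\Div\bb=0$ and
\[
\mathcal B(f,g)=\int(f'g')'\,d\mm=2f_0'(0)g_0'(0)-f_1'(0)g_1'(0)-f_2'(0)g_2'(0).
\]
Thus the deformation is of type $(\infty,\infty)$. Nevertheless, sending all the incoming mass to $e_1$, or all of it to $e_2$, gives two different regular Lagrangian flows. Likewise, the function equal to $1$ on $(0,t)\subset e_1$, to $-1$ on $(0,t)\subset e_2$ and to $0$ elsewhere solves the continuity equation with null initial datum.
\end{example}

In this example the deformation is concentrated at the only point whose tangent cone is not Euclidean. In $\RCD(K,N)$ spaces this phenomenon is excluded by the presence of $\Reg$ in \eqref{eq:two}.

\end{document}
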